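\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bE}{\mathbf E}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{\mathbf{tr}}

\newtheorem{theor}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{propos}[lem]{Proposition}
\newtheorem{corol}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}
\numberwithin{equation}{section}

\title{Convergent normal form for real hypersurfaces of arbitrary type}
\author{Claude}
\date{Autonomous unpublished manuscript}

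\begin{document}

\begin{abstract}
We construct a complete convergent normal form at every point of a holomorphically nondegenerate real-analytic hypersurface in $\C^N$, $N\geq2$. Points of infinite type are included, although formal equivalence does not imply holomorphic equivalence there. The normal form is not determined by formal data. It contains a fixed finite number of exceptional monomials, whose degrees are governed by an auxiliary radius. For generically Levi-nondegenerate hypersurfaces, and so for all Levi-nonflat hypersurfaces in $\C^2$, the normalization conditions are those of Chern and Moser with polynomials in place of zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{normal form} equips a geometric structure with preferred coordinates, and turns the equivalence problem into a comparison of coefficients. One usually normalizes Taylor series order by order and then proves convergence. At a singular point the second step may fail however the first is carried out, because formally equivalent objects need not be analytically equivalent. The classical example is a linear differential system with an irregular singularity. Yet a convergent transformation still gives such a system rational coefficients (Birkhoff \cite{Bir}), and these coefficients carry its Stokes invariants.

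For real-analytic hypersurfaces in complex space, the equivalence problem is Poincar\'e's \emph{local problem}. Chern and Moser \cite{CM} solved it at Levi-nondegenerate points by a convergent normal form. Kossovskiy and Zaitsev obtained convergent normal forms at generic Levi degeneracies \cite{KZ} and for certain points of finite type in $\C^2$ \cite{KZ2}. Kol\'a\v r and Kossovskiy \cite{KK} treated everywhere $2$-nondegenerate hypersurfaces in $\C^3$. Formal normal forms at Levi-degenerate points were given by Ebenfelt \cite{Eb}, Kol\'a\v r \cite{Ko} and Kol\'a\v r, Meylan and Zaitsev \cite{KMZ}; that of \cite{Ko} can diverge \cite{Ko2}. See the survey \cite{KKZ}, and \cite{LS,OSV} for convergence theorems under nondegeneracy or regularity assumptions.

At points of \emph{infinite type} the obstacle is of a different kind. Kossovskiy and Shafikov \cite{KS} found hypersurfaces in $\C^2$ which are formally but not holomorphically equivalent, so no formal normal form can classify such points. The closest earlier work is that of Ebenfelt, Kossovskiy and Lamel \cite{EKL}, which builds on \cite{ELZ,KLS}. They constructed a normal form at nonresonant points of generic infinite type in $\C^2$. It converges for hypersurfaces of $1$-infinite type or of Fuchsian type, and is otherwise formal or smooth. They remark that a convergent normal form cannot be expected in general, and they leave open both the Stokes phenomenon and the nongeneric points \cite[Section 1.5]{EKL}.

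\medskip
In this paper we construct a complete convergent normal form at \emph{every} point of a holomorphically nondegenerate hypersurface, in any dimension. Recall that $M$ is \emph{holomorphically nondegenerate} if no nonzero germ of a holomorphic $(1,0)$ vector field is tangent to it. This hypothesis is the natural limit of the theory, since any other germ has automorphisms tangent to the identity to arbitrarily high order. We make no assumption on the type, the Levi form or resonances.

As in \cite{CM,KZ}, the normalization reduces to ordinary differential equations along a transverse curve. Here these equations may have an irregular singularity, and their formal solution may diverge. The remedy is visible in Euler's equation $u^2y'-y+u=0$. Its formal solution $\sum(j-1)!\,u^j$ diverges, but the sum of the terms with $j<d$ solves
$$u^2y'-y+u=(d-1)!\,u^d .$$
For $d\approx1/r$ the new term is exponentially small on the disc $|u|<r$. We show that a fixed number of such monomials always suffices, and that their coefficients are uniquely determined and invariant. The price is that the normal form depends on the radius $r$: the complete invariant is the germ at $r=0$ of a family of convergent normal forms. Analytic normal forms that are not determined by formal data are known for planar saddle-nodes (Loray \cite{Lo}, Sch\"afke and Teyssier \cite{ST}), and an auxiliary parameter appears in \'Ecalle's spherical synthesis \cite{Ec}.

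\medskip
We now state the results. The coordinates are $(z,w)=(z,u+iv)\in\C^n\times\C$. By $O(j)$ we denote series vanishing at $0$ to order at least $j$.

Given integers $k,\ell\geq1$, we call a germ $H$ of a biholomorphism of $(\C^{n+1},0)$ \emph{$r$-small} if the components of
$$\partial_z^\alpha(H-\id)(0,w),\qquad|\alpha|\leq\ell,$$
extend holomorphically to $|w|<r$ and are bounded there by $|w|^k$.

By \emph{exceptional spaces} we mean a family $\cP_r$ of spaces of real vector-valued polynomials in $u$, defined for small $r>0$. Each is spanned by $\iota$ monomials $u^je_i$, where $\iota\geq0$ does not depend on $r$. The exponents $j$ are bounded by a fixed power of $1/r$ and tend to infinity as $r\to0$.

\begin{dfn}\label{complete}
A family $\cN_r$ of sets of real-analytic germs is a \emph{complete convergent normal form} of order $K$ for a class $\cC$ of germs if, for suitable $k,\ell$, every $M\in\cC$ has the following properties.
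\begin{enumerate}
\item For all small $r$ there is exactly one $r$-small biholomorphism $H_r$ such that $N_r(M):=H_r^{-1}(M)$ belongs to $\cN_r$.
\item If $\varphi=\id+O(K+1)$ is a biholomorphism, then $\varphi(M)\in\cC$, and for all small $r$ its normalizing map is $\varphi\circ H_r$. In particular $N_r(\varphi(M))=N_r(M)$.
\end{enumerate}
\end{dfn}

For a hypersurface $v=\Phi(z,\bar z,u)$, let $\Phi_{ab}$ be the part of $\Phi$ of bidegree $(a,b)$ in $(z,\bar z)$. Given integers $m_j\geq0$ and signs $\varepsilon_j$, put
$$\tr:=\sum_{j=1}^n\varepsilon_ju^{m_*-m_j}\frac{\partial^2}{\partial z_j\partial\bar z_j},\qquad m_*:=\max_j m_j .$$

\begin{theor}\label{T1}
Let $M_0\subset\C^{n+1}$ be a germ, at an arbitrary point, of a real-analytic hypersurface which is Levi-nondegenerate at its generic points. After a holomorphic change of coordinates, there exist $m_j$, $\varepsilon_j$, an integer $K$, a polynomial $T(u)$ and exceptional spaces $\cP_r$ such that the hypersurfaces
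\begin{equation}\label{nf1}
v=\sum_{j=1}^n\varepsilon_ju^{m_j}|z_j|^2+2\re\sum_{|\alpha|\geq2}\sum_{j=1}^np_{\alpha j}(u)z^\alpha\bar z_j+\sum_{a,b\geq2}\Phi_{ab}(z,\bar z,u),
\end{equation}
where the $p_{\alpha j}$ are polynomials of degree $<m_j$ and
\begin{equation}\label{nf1b}
\bigl(\tr\Phi_{22},\ \tr^2\Phi_{32},\ \tr^3\Phi_{33}\bigr)\in T+\cP_r,
\end{equation}
form a complete convergent normal form of order $K$ for the class of all germs having the same $K$-jet as $M_0$.
\end{theor}

In \eqref{nf1b} the traces are identified with the vectors of their real coefficients. When all $m_j$ vanish and the right-hand side of \eqref{nf1b} is zero, these are the conditions of Chern and Moser. In $\C^2$ the theorem applies at every point of every Levi-nonflat hypersurface.

For hypersurfaces which may be Levi-degenerate everywhere we use the complex defining equation
$$\bar w=\Theta(z,\bar z,w)=\sum_{\alpha,\beta}\Theta_{\alpha\beta}(w)z^\alpha\bar z^\beta .$$

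\begin{theor}\label{T2}
Let $M_0\subset\C^{n+1}$ be any germ of a holomorphically nondegenerate real-analytic hypersurface. After a holomorphic change of coordinates, there exist
\begin{itemize}
\item integers $\ell,K,m_1,\dots,m_n$ and multiindices $\beta_1,\dots,\beta_n$,
\item a finite list $E$ of functions $\re\Theta_{\alpha\beta}(u)$, $\im\Theta_{\alpha\beta}(u)$ with $|\alpha|,|\beta|\leq\ell$,
\item a polynomial $T(u)$ and exceptional spaces $\cP_r$,
\item an integer-valued biholomorphic invariant $\nu$ of germs,
\end{itemize}
such that the conditions
\begin{equation}\label{nf2}
\Theta(z,0,w)=w,\qquad\deg\Theta_{\alpha\beta_j}<m_j\ \ (|\alpha|>\ell,\ 1\leq j\leq n),\qquad E\in T+\cP_r
\end{equation}
define a complete convergent normal form of order $K$ for the class of all germs $M$ having the same $K$-jet as $M_0$ and satisfying $\nu(M)\leq\nu(M_0)$.
\end{theor}

Let $\cC$ be the class in either theorem. The invertible $K$-jets preserving the $K$-jet of $M_0$ form a finite-dimensional real algebraic group $\mathcal G$. We represent its elements by polynomial maps. Any germ equivalent to a member of $\cC$ is taken into $\cC$ by a polynomial map, so the next statement solves the local problem for holomorphically nondegenerate hypersurfaces.

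\begin{corol}\label{C1}
Two germs $M,M'\in\cC$ are biholomorphic if and only if there is $g\in\mathcal G$ such that $N_r(g(M))=N_r(M')$ for all small $r$. Equality for one $r$ is sufficient. Every biholomorphism $M\to M'$ has the form $H_r'\circ H_r^{-1}\circ g$ for all small $r$, where $g$ is its $K$-jet and $H_r,H'_r$ are the normalizing maps of $g(M)$ and $M'$.
\end{corol}

\begin{corol}\label{C2}
Each Taylor coefficient of $N_r(M)$ is independent of $r$ for small $r$, and the resulting formal hypersurface has no exceptional terms. If $\iota=0$, then $N_r(M)$ does not depend on $r$, and every formal equivalence between members of $\cC$ converges.
\end{corol}

Thus the exceptional terms cannot be avoided: necessarily $\iota>0$ for the examples of \cite{KS}. We do not claim that our $\iota$ is the smallest possible. The exceptional monomials are selected by maximizing a determinant, and we give no closed formula for their degrees.

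\section{Notations and preliminaries}

We write $\cO=\R\{u\}$, $\K=\cO[1/u]$ and $\cD=\K[\partial]$, where $\partial=d/du$. The order of vanishing of a series $h$ at $0$ is $\ord h$, and a bar over a series conjugates its coefficients. For Laurent series we use the submultiplicative norms
$$|h|_\rho=\sum_j|h_j|\rho^j,$$
summed over the components if $h$ is a vector or a matrix.

All hypersurfaces are germs $v=\Phi(z,\bar z,u)$ with $\Phi=O(2)$, equivalently $\bar w=\Theta(z,\bar z,w)$. The coordinates are \emph{normal} if $\Phi(z,0,u)=0$, that is, if $\Theta(z,0,w)=w$. This means that the hypersurface contains the $u$-axis and that the Segre variety of $(0,u)$ is $\{w=u\}$; see \cite{BER}. We write $\Theta_\beta(z,w)$ and $\Phi_\beta(z,u)$ for the coefficients of $\bar z^\beta$. In normal coordinates $\Theta_\beta=-2i\Phi_\beta$ for $|\beta|=1$.

\medskip
\noindent{\bf Normal coordinates along a curve.}
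Let $H=(F,G)$ be a biholomorphism fixing $0$. Write $F=\sum F_\alpha(w)z^\alpha$ and $q(u)=\re G(0,u)$. The hypersurface $N=H^{-1}(M)$ is in normal coordinates if and only if $H(0,u)\in M$ and $H$ maps $\{w=u\}$ into the Segre variety of $H(0,u)$. In formulas,
\begin{equation}\label{G}
G(z,w)=\bar\Theta\bigl(\bar F_0(w),F(z,w),\bar G_0(w)\bigr),\qquad G_0:=q+i\Phi(F_0,\bar F_0,q).
\end{equation}
So $F$ and $q$ can be chosen freely, subject to invertibility, and they determine $G$. In particular, every real-analytic curve in $M$ through $0$ that is transverse to $T_0^\C M$ is the $u$-axis of some normal coordinates.

Fix $\ell\geq1$, and put $D=1+2n\binom{n+\ell}{n}$ and $s=2\ell$. The \emph{data} $\eta\in\cO^D$ of $H$ consist of $q-u$ and of the real and imaginary parts of the coefficients of $z^\alpha$ in $F-z$, for $|\alpha|\leq\ell$. Let $H_\eta$ be the map \eqref{G} with data $\eta$ and with $F_\alpha=0$ for $|\alpha|>\ell$. By \eqref{G}, any $H$ with data $\eta$ factors as
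\begin{equation}\label{factor}
H=H_\eta\circ H',\qquad H'(z,w)=(z+f(z,w),w),\qquad f=O(|z|^{\ell+1}).
\end{equation}

The defining equation of $N$ modulo $(z)^{\ell+1}+(\bar z)^{\ell+1}$ depends only on $H$ modulo $(z)^{\ell+1}$. Hence its coefficients $\Phi_{\alpha\beta}(u)$ and $\Theta_{\alpha\beta}(u)$ with $|\alpha|,|\beta|\leq\ell$ depend only on $\eta$ and $M$. They are derivatives of order at most $s$ of an implicit function, so they have the form
\begin{equation}\label{universal}
\mathcal R\Bigl(\eta,\eta',\dots,\eta^{(s)};\ (j^s\Phi)(F_0,\bar F_0,q)\Bigr).
\end{equation}
Here $\mathcal R$ is a rational function independent of $M$, which is regular at $(0;j^s\Phi(0))$.

\medskip
\noindent{\bf Normalization of the Segre map.}
Fix multiindices $\beta_1,\dots,\beta_n$ with $1\leq|\beta_j|\leq\ell$. For $N$ in normal coordinates put
$$L_N(w)=\bigl(\partial_{z_i}\Theta_{\beta_j}(0,w)\bigr)_{j,i}.$$
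Let $L_0$ be such a matrix with $m:=\ord\det L_0<\infty$. Column operations over $\C\{w\}$ make $L_0$ lower triangular, with diagonal entries $w^{m_1},\dots,w^{m_n}$. Therefore each $g\in\C\{w\}^n$ has a unique decomposition
\begin{equation}\label{division}
g=L_0h+p,\qquad\deg p_j<m_j,
\end{equation}
and $g\mapsto h$ is bounded in $|\cdot|_\rho$ for each small $\rho$. The same is true for any $L=L_0+O(m+1)$, since $L=L_0(I+O(1))$.

\begin{lem}\label{tail}
Let $N_1$ be in normal coordinates, with $L_{N_1}=L_0+O(m+1)$. There is a unique formal $f=O(|z|^{\ell+1})$ such that the preimage of $N_1$ under $(z+f,w)$ satisfies $\deg\Theta_{\alpha\beta_j}<m_j$ for all $|\alpha|>\ell$ and all $j$. This $f$ converges.
\end{lem}

\begin{proof}
If $\Theta^1$ defines $N_1$, the preimage is given by
$$\bar w=\Theta^1\bigl(z+f(z,w),\bar z+\bar f(\bar z,\bar w),w\bigr).$$
So it is in normal coordinates, and $\Theta_\beta(z,w)=\Theta^1_\beta(z+f,w)$ for $|\beta|\leq\ell$. Write $(\Theta^1_{\beta_j})_j=L_{N_1}(w)z+\theta(z,w)$ with $\theta=O(|z|^2)$. The required condition is
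$$f=-\mathcal W\bigl(\theta(z+f,w)\bigr),$$
where $\mathcal W$ discards the terms of degree $\leq\ell$ in $z$ and applies the quotient map in \eqref{division}, for $L_{N_1}$, to the remaining coefficients. This determines $f$ by induction on the degree in $z$. In the norm $\sum|f_\alpha|_\rho\tau^{|\alpha|}$, with $\rho$ fixed, the right-hand side has size $O(\tau^2)$ and Lipschitz constant $O(\tau)$ on the ball of radius $\tau$. It is thus a contraction for small $\tau$.
\end{proof}

\noindent{\bf Matrices of differential operators.}
The ring $\cD$ has a skew field of left and right fractions, over which row rank and column rank agree. For a $D\times D$ matrix $P$ over $\cD$ put
$$\nu(P)=\dim_\K\bigl(\cD^{1\times D}/\cD^{1\times D}P\bigr),$$
and call $P$ \emph{nondegenerate} if this number is finite. We write $\deg$ for the order of a differential operator.

\begin{lem}\label{rows}
Let $\deg P\leq s$. If $P$ is degenerate, then $aP=0$ for a row $a\neq0$ with $\deg a\leq Ds^2$, and $Pv=0$ for a column $v\neq0$. If $P$ is nondegenerate, then $\nu(P)\leq Ds$, and every row $a\neq0$ satisfies $aP\neq0$ and $\deg a\leq\deg(aP)+Ds^2$.
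\end{lem}

\begin{proof}
Suppose that the leading coefficient vectors of the rows are linearly dependent. Among the rows involved, take one of highest order, and lower its order by adding multiples of derivatives of the others. The sum of the orders of the rows is at most $Ds$. So the process ends with a matrix $\tilde P=WP$, where $W$ is invertible and $\deg W\leq Ds^2$.

If $\tilde P$ has a zero row, then $P$ has rank less than $D$ and we are in the first case. Otherwise its leading coefficient vectors are independent. Then $\nu(P)\leq Ds$ and $\deg(b\tilde P)\geq\deg b$ for all rows $b$, which gives the second case.
\end{proof}

\section{Singular differential equations along the curve}

In this section $P_0$ is a nondegenerate $D\times D$ matrix of order $\leq s$ with coefficients in $\cO$. We put $\nu=\nu(P_0)$ and $\sigma=\nu+1+Ds^2$.

We also fix a set $\cI\subset\{1,\dots,D\}$ which is \emph{sufficient}. By this we mean that, for some matrix $V$ over $\cD$, the rows of
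$$\Pi:=I-P_0V$$
with indices outside $\cI$ vanish. The full set is sufficient, with $V=0$.

The letter $C$ denotes constants depending only on $P_0$ and $V$, which may increase from one occurrence to the next. The radii $\rho,r$ are small, so that $\rho^{-C}$ absorbs constant factors.

\subsection{The linearized equation}

\mbox{}\\

\noindent{\bf Reduction to a first order system.}
Let $P$ have order $\leq s$ and coefficients in $\cO$. We call $P$ \emph{$\lambda$-close to $P_0$ at radius $\rho$} if the coefficients of $P-P_0$ are $O(\lambda)$, and if they and their first $\sigma$ derivatives have $|\cdot|_\rho\leq\rho^\lambda$. The leading part of $P_0$ may be singular, so a close operator may have a larger $\nu(P)$. We have to exclude this.

The images of the rows $\partial^je_i$, $j\leq\nu$, span $\cD^{1\times D}/\cD^{1\times D}P_0$. Choose a basis among them, and let $X$ be the $\nu\times D$ matrix formed by these rows.

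\begin{lem}\label{reduction}
Let $\lambda$ be large, $\rho$ small, and $P$ be $\lambda$-close to $P_0$ at radius $\rho$. Then $P$ is nondegenerate. If moreover $\nu(P)\leq\nu$, there are matrices $A,U$ over $\K$ and $B,S,Y,Z$ over $\cD$, with $\deg B,\deg S\leq\sigma$, such that $\nabla:=\partial-A$ satisfies
\begin{gather}
\nabla X=BP,\qquad UX+SP=I,\label{id1}\\
PU=Y\nabla,\qquad PS+YB=I,\qquad\nabla Z+BY=I.\label{id2}
\end{gather}
The coefficients of $A,B,U,S$ differ from those of the matrices $A_0,B_0,U_0,S_0$ belonging to $P_0$ by series which are $O(\lambda-C)$ and have $|\cdot|_\rho\leq\rho^{\lambda-C}$.
\end{lem}

\begin{proof}
Consider the $\K$-space of rows of order $\leq\sigma+s$. The rows of $X$ and of $\partial^jP_0$, $j\leq\sigma$, are independent. Complete them to a basis by rows of the form $\partial^je_i$. The inverse of the matrix of this basis has a pole of order $\leq C$ and norm $\leq\rho^{-C}$. By the Neumann series we still have a basis after replacing $P_0$ by $P$, and the inverse matrix changes by a series which is $O(\lambda-C)$ and has norm $\leq\rho^{\lambda-C}$.

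By Lemma \ref{rows}, $P$ is nondegenerate and the rows of $X$ are independent modulo $\cD^{1\times D}P$. If $\nu(P)\leq\nu$, they form a basis of the quotient. Each row of $\partial X$ or of $I$ then equals $\xi X+aP$ with $\xi\in\K^{1\times\nu}$, and $\deg a\leq\sigma$ by Lemma \ref{rows}. This is its expansion in the basis above. We obtain \eqref{id1} together with the estimates.

By \eqref{id1}, right multiplication by $X$ maps $\cD^{1\times\nu}/\cD^{1\times\nu}\nabla$ onto $\cD^{1\times D}/\cD^{1\times D}P$. Both spaces have dimension $\nu$, so this is an isomorphism. It annihilates the rows of $PU$ and of $I-XU$. Hence $PU=Y\nabla$ and $I-XU=Z\nabla$ for some $Y,Z$. Now
$$(I-PS)P=PUX=YBP,\qquad(I-\nabla Z)\nabla=\nabla XU=BY\nabla .$$
Cancelling $P$ and $\nabla$ gives \eqref{id2}.
\end{proof}

The identities show that
\begin{equation}\label{equiv}
Py=c\quad\Longleftrightarrow\quad y=Ux+Sc\ \text{ for some $x$ with }\nabla x=Bc,
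\end{equation}
and that $x=Xy$ when $Py=c$ is given. In particular, at each small $u_0\neq0$, a nondegenerate $P$ is surjective on formal series in $u-u_0$, with kernel of dimension $\nu(P)$.

\medskip
\noindent{\bf An estimate on small discs.}
Put $\nabla_0=\partial-A_0$. Formal solutions of $\nabla_0x=f$ may diverge. The point of part (c) below is that the convergent ones obey a bound which is polynomial in $1/\rho$.

\begin{lem}\label{apriori}
There is an integer $b$ with the following properties.
\begin{enumerate}
\item[(a)] If $x$ is formal and $\ord x\geq b$, then $\ord x\geq\ord(\nabla_0x)-C$.
\item[(b)] Every formal $f$ with $\ord f\geq b+C$ equals $\nabla_0x$ for a formal $x$ with $\ord x\geq b$.
\item[(c)] If $x\in u^b\cO^\nu$, then $|x|_\rho\leq\rho^{-C}|\nabla_0x|_\rho$ for all small $\rho$, independently of $x$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the formal classification of Hukuhara, Turrittin and Levelt \cite{Tu,Le}. After a substitution $u=t^e$, a transformation in $GL_\nu(\C((t)))$ makes the system block diagonal, with blocks $t\partial_t-tq_j'(t)-R_j$. Here $q_j\in t^{-1}\C[t^{-1}]$ are scalar and the $R_j$ are constant matrices. Truncating this transformation at a high order, we obtain a convergent meromorphic substitution $x\mapsto\zeta$ which turns $\nabla_0x=f$ into
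$$t\zeta_j'-(tq_j'+R_j)\zeta_j=g_j+t(\tilde R\zeta)_j .$$
The matrix $\tilde R$ is holomorphic, and $g$ is $f$ times an invertible meromorphic matrix.

Let $p_j\geq0$ be the order of the pole of $q_j$, and let $a>1+\max\|R_j\|$ be an integer. Comparing lowest terms, we see that $\zeta\mapsto g$ maps the formal series $O(t^a)$ bijectively onto those with $g_j=O(t^{a-p_j})$. This gives (a) and (b). By uniqueness, the solution is a real series in $u$ whenever $f$ is.

For (c), we claim that each small $t$ is joined to $0$ by a path along which $\re q_j$ does not increase as we travel from $0$ to $t$. The path consists of a radial segment followed by an arc of the circle of radius $|t|$. For $q_j=0$ this is clear. Otherwise $q_j=\gamma t^{-p}(1+O(t))$ with $\gamma\neq0$ and $p=p_j\geq1$. Starting at $t$, move along the circle with $\re q_j$ increasing until a local maximum $t_0$ is reached. The first and second derivative tests give $\arg(\gamma t_0^{-p})=O(|t|)$. Hence $\re(\tau q_j'(\tau))<0$ on the segment from $0$ to $t_0$, which proves the claim.

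Fix $a$, and take $b$ so large that $\zeta$ and $g$ are $O(t^a)$. Along the path just found,
$$\zeta_j(t)=\int_0^te^{q_j(t)-q_j(\tau)}(t/\tau)^{R_j}\bigl(g+\tau\tilde R\zeta\bigr)_j(\tau)\,\frac{d\tau}{\tau}.$$
The exponential has modulus at most $1$, and $\|(t/\tau)^{R_j}\|\leq C|t/\tau|^{\|R_j\|}$. So on a small disc $|t|\leq\delta$,
$$\sup|\zeta/t^a|\leq C\sup|g/t^a|+C\delta\sup|\zeta/t^a| .$$
We absorb the last term and apply the maximum principle, obtaining $\sup|\zeta|\leq C\sup|g|$.

If $f=\nabla_0x$ has $|f|_\rho<\infty$, then $x$ continues to the disc $|u|<\rho$, because the equation is linear with no singularity other than $0$. On this disc we get $\sup|x|\leq\rho^{-C}|f|_\rho$. The equation then gives the same bound for $\sup|x'|$. Finally $|x|_\rho\leq C\rho\sup|x'|$ by the Cauchy--Schwarz inequality and Parseval's identity.
\end{proof}

\noindent{\bf Choice of the exceptional monomials.}

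\begin{lem}\label{exceptional}
There are exceptional spaces $\cP_r$ supported in the components $\cI$, integers $2\leq d=d(r)\leq r^{-C}$ bounding their degrees, and an integer $b'$, with the following property. Let
$$\rho\in I_r:=[\,r-r/d,\ r+r/d\,],\qquad\ord f\geq b',\qquad|f|_\rho<\infty .$$
Then there is a unique pair $x\in u^b\cO^\nu$, $p\in\cP_r$ with $\nabla_0x=f+B_0p$, and
$$|x|_\rho+|p|_\rho\leq r^{-C}|f|_\rho .$$
\end{lem}

\begin{proof}
\emph{Step 1: the space of obstructions.}
Let $\cQ$ be the space of convergent $f$ with $\ord f\geq b+C$, as in Lemma \ref{apriori}(b), modulo those lying in $\nabla_0(u^b\cO^\nu)$. Write $[f]$ for the class of $f$. Truncating the formal solution shows that every class has representatives of arbitrarily high order.

Put $\mathcal Jf=A_0\int_0^uf$. For $f$ of high order we have $f=\nabla_0\int_0^uf+\mathcal Jf$, and hence
$$[f]=[\mathcal Jf],\qquad\ord\mathcal Jf\geq\ord f-C,\qquad|\mathcal Jf|_\rho\leq\rho^{-C}|f|_\rho/\ord f .$$
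For fixed $\rho$, choose $n_\rho$ so large that $\mathcal J$ at least halves the norm of any series of order $\geq n_\rho$. Replace the part of $f$ of degree $\geq n_\rho$ by its image under $\mathcal J$, and repeat. The process converges, and so does the sum of the primitives used. It yields a polynomial $f^\flat$ of degree $<n_\rho$, linear in $f$, with $[f^\flat]=[f]$ and $|f^\flat|_\rho\leq2|f|_\rho$.

Every polynomial can be reduced in this way at one fixed radius. Hence $\iota:=\dim\cQ$ is finite, and $f\mapsto[f]$ is continuous for each norm $|\cdot|_\rho$. (The number $\iota$ is the irregularity of $\nabla_0$ in the sense of Malgrange \cite{Ma}.)

\emph{Step 2: representing classes in the components $\cI$.}
Let $Y,Z$ belong to $P_0$. By \eqref{id1} and \eqref{id2},
$$f=B_0\Pi Yf+\nabla_0(Z+XVY)f .$$
Put $\Omega=\Pi Y\mathcal J^{j_0}$, where $j_0=\deg(\Pi Y)+\sigma+1$. Fix $b_1$ so that $[B_0c]$ is defined whenever $\ord c\geq b_1$. If $b'$ is large and $\ord f\geq b'$, then $\Omega f$ is supported in $\cI$, has order $\geq\max(b_1,\ord f-C)$, and satisfies
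$$[f]=[B_0\Omega f].$$

In the norms $\sum(1+|j|)^\mu|h_j|\rho^j$, a derivative loses one unit of $\mu$ and an integration gains one. Each of these operations, and multiplication by a fixed element of $\K$, costs at most a factor $\rho^{-C}$. So for $\ord f\geq b'$ and for $j\geq C$,
\begin{equation}\label{Omega}
|\Omega f|_\rho\leq\rho^{-C}|f|_\rho,\qquad|\Omega B_0(\rho^{-j}u^je_i)|_\rho\leq\rho^{-C}/j .
\end{equation}

\emph{Step 3: a basis of maximal volume.}
For small $\rho_1$ consider the vectors
$$v_{ji}=[B_0(\rho_1^{-j}u^je_i)]\in\cQ,\qquad j\geq b_1,\quad i\in\cI .$$
They span $\cQ$, by Step 2 and continuity. They tend to $0$ as $j\to\infty$, by continuity at the radius $\rho_1/2$. As in Auerbach's lemma, choose $\iota$ of them whose determinant has maximal modulus. By Cramer's rule, every $v_{ji}$ has coordinates of modulus at most $1$ in this basis. Consequently, if $c$ is supported in $\cI$ and $\ord c\geq b_1$, then
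\begin{equation}\label{coords}
\text{the coordinates of $[B_0c]$ have modulus at most $|c|_{\rho_1}$.}
\end{equation}

Let $v_{ji}$ be a basis vector with $j$ large. Applying \eqref{coords} to $c=\Omega B_0(\rho_1^{-j}u^je_i)$ and using \eqref{Omega}, we get $1\leq\rho_1^{-C}/j$. So the chosen exponents are at most $\rho_1^{-C}$.

Next, for fixed $j$, the class $[B_0u^je_i]$ is a finite combination of classes $[B_0u^le_{i'}]$ with $l>j$ and $i'\in\cI$, because classes have representatives of arbitrarily high order. The coordinates of $v_{ji}$ are therefore $O(\rho_1)$, and $v_{ji}$ is not a basis vector when $\rho_1$ is small. So the chosen exponents tend to infinity as $\rho_1\to0$.

\emph{Step 4: conclusion.}
Take $d=\lceil(r/2)^{-C}\rceil$ and $\rho_1=r-r/d$, and let $\cP_r$ be spanned by the chosen monomials. There is a unique $p\in\cP_r$ with $[f+B_0p]=0$. By \eqref{coords} and \eqref{Omega}, $|p|_{\rho_1}\leq r^{-C}|f|_\rho$. Since $(\rho/\rho_1)^d\leq9$, such a bound also holds for $|p|_\rho$. It holds for $|B_0p|_\rho$ as well, because $\deg p\leq d$. Lemma \ref{apriori}(a) and (c) now give the uniqueness of $x$ and its estimate.
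\end{proof}

Put $\|h\|_\rho=\sum_{j\leq s+\sigma}|h^{(j)}|_\rho$.

\begin{propos}\label{linear}
There are integers $\lambda,b''$ such that the following holds for small $r$. Let $\rho'<\rho$ lie in $I_r$, let $P$ be $\lambda$-close to $P_0$ at radius $\rho$, and let $\nu(P)\leq\nu$.
\begin{enumerate}
\item[(a)] If $y$ is formal and $\ord y\geq b+\nu$, then $\ord y\geq\ord(Py)-C$.
\item[(b)] If $\ord c\geq b''$ and $|c|_\rho<\infty$, there is a unique pair $y\in u^{b+\nu}\cO^D$, $p\in\cP_r$ with $Py=c+p$ and $\|y\|_{\rho'}<\infty$. It satisfies
$$\|y\|_{\rho'}+|p|_{\rho'}\leq(\rho-\rho')^{-C}|c|_\rho .$$
\end{enumerate}
\end{propos}

\begin{proof}
For large $\lambda$, Lemma \ref{apriori}(a) remains true with $\nabla$ in place of $\nabla_0$. Then (a) follows from \eqref{id1} with $x=Xy$.

By \eqref{equiv}, for (b) we must solve $\nabla x=Bc+Bp$. This is the equation $\nabla_0x=f+B_0p$ with
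$$f=Bc+(A-A_0)x+(B-B_0)p .$$
Let $(x_f,p_f)$ be the pair given by Lemma \ref{exceptional}. The linear map
$$f\mapsto(A-A_0)x_f+(B-B_0)p_f$$
preserves the condition $\ord f\geq b'$. At every radius in $[\rho',\rho]$ its norm is at most $r^{\lambda-C}\leq1/2$; here we use $\deg p_f\leq d\leq r^{-C}$. So the equation for $f$ has a unique solution at the radius $(\rho+\rho')/2$.

Put $y=Ux+S(c+p)$. We have $\ord x\geq\ord(c+p)-C$, so $\ord y\geq b+\nu$ if $b''$ is large and $r$ is small. Cauchy's inequalities give the estimate.

Finally, suppose that $Py=p$. With $x=Xy$, the series $f=(A-A_0)x+(B-B_0)p$ is a fixed point of the same contraction at the radius $\rho'$. Hence $f$, $x$, $p$ and $y$ all vanish.
\end{proof}

\subsection{Convergence of the normalizing transformation}

\mbox{}\\

\noindent{\bf The nonlinear equation.}
Let $\bE$ be a real-analytic germ at the origin of $\R\times(\R^D)^{s+1}$ with values in $\R^D$. We write $\bE[\eta]=\bE(u,\eta,\dots,\eta^{(s)})$, and denote by $P_\eta$ the linearization of this operator at $\eta$.

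\begin{propos}\label{nonlinear}
Let $\bE_0$ be such a germ, whose linearization at $\eta=0$ is $P_0$. For every large $k$, and every $K_1$ large compared with $k$, the following holds. Let $T$ be the part of $\bE_0[0]$ of degree $<K_1$. Suppose that $\bE=\bE_0+O(K_1)$, and that $\nu(P_\eta)\leq\nu$ whenever $\eta\in u^k\cO^D$ and $P_\eta$ is nondegenerate.

Then for all small $r$ there is a unique $\eta\in\cO^D$, holomorphic on $|u|<r$ with components bounded by $|u|^k$, such that
$$\bE[\eta]\in T+\cP_r .$$
Its components are in fact bounded by $|u|^{k+1}$. Moreover, every formal $\tilde\eta=O(k)$ satisfies
\begin{equation}\label{formal}
\ord(\tilde\eta-\eta)\geq\ord\bigl(\bE[\tilde\eta]-\bE[\eta]\bigr)-C .
\end{equation}
\end{propos}

\begin{proof}
The smallness of $r$ may depend on $\bE$, but the constants $C$ do not. Let $\rho\in I_r$. If $\eta=O(k)$ and $\|\eta\|_\rho\leq r^{k-C}$, then for large $k$ the operator $P_\eta$ is $\lambda$-close to $P_0$ at radius $\rho$. It is nondegenerate by Lemma \ref{reduction}, so Proposition \ref{linear} applies to it. For $\|h\|_\rho\leq r$ with $\ord h>s$, the remainder
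$$R_\eta(h)=\bE[\eta+h]-\bE[\eta]-P_\eta h$$
satisfies
$$|R_\eta(h)|_\rho\leq r^{-1}\|h\|_\rho^2,\qquad\ord R_\eta(h)\geq2(\ord h-s).$$
The second inequality also holds for formal $h$.

\emph{Existence.} We use Newton's method on the radii $\rho_j=r+2^{-j}r/d$. Start with $\eta_0=0$ and $p_0=0$, and put $c_j=T+p_j-\bE[\eta_j]$. Solve $P_{\eta_j}h_j=c_j+p'_j$ by Proposition \ref{linear}, and set
$$\eta_{j+1}=\eta_j+h_j,\qquad p_{j+1}=p_j+p_j' .$$
Then $c_{j+1}=-R_{\eta_j}(h_j)$. Writing $\epsilon_j=|c_j|_{\rho_j}$, we have $\epsilon_0\leq r^{K_1-1}$ and
$$\|h_j\|_{\rho_{j+1}}+|p'_j|_{\rho_{j+1}}\leq2^{Cj}r^{-C}\epsilon_j,\qquad\epsilon_{j+1}\leq4^{Cj}r^{-2C-1}\epsilon_j^2 .$$
For large $K_1$ and small $r$, induction gives
$$\epsilon_j\leq r^{K_1-1+j},\qquad\ord c_j\geq K_1,\qquad\ord h_j\geq K_1-C .$$
Here we use that the elements of $\cP_r$ are $O(K_1)$ for small $r$. These bounds keep each $\eta_j$ in the range where Proposition \ref{linear} applies. The limit $\eta$ satisfies $\bE[\eta]\in T+\cP_r$, $\ord\eta\geq k+1$ and $|\eta|_r\leq r^{k+1}$. It is therefore bounded by $|u|^{k+1}$.

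\emph{Uniqueness.} Let $\eta$ and $\eta+h$ be two solutions. Then $P_\eta h=-R_\eta(h)+p$ with $p\in\cP_r$. Put
$$\rho_j'=r-r/d+2^{-j-1}r/d,\qquad\theta_j=\|h\|_{\rho'_j}.$$
By Cauchy's inequalities, $\|\eta\|_{\rho'_0}$ and $\theta_0$ are at most $r^{k-C}$. Proposition \ref{linear}(b) gives $\theta_{j+1}\leq2^{Cj}r^{-C}\theta_j^2$. For large $k$ this forces $\theta_j\to0$, so $h=0$.

Finally, let $h=\tilde\eta-\eta$ be formal. Proposition \ref{linear}(a) gives
$$\ord h\geq\min\bigl\{\ord(\bE[\tilde\eta]-\bE[\eta]),\ 2(\ord h-s)\bigr\}-C .$$
Since $\ord h\geq k$ is large, \eqref{formal} follows.
\end{proof}

\noindent{\bf Normalization of a hypersurface.}
A \emph{scheme} consists of an integer $\ell$, multiindices $\beta_1,\dots,\beta_n$ as in Section 2, and a map $N\mapsto E(N)\in\cO^D$ on hypersurfaces in normal coordinates. Each component of $E(N)$ is required to be a fixed $\R[u]$-linear combination of real and imaginary parts of coefficients $\Theta_{\alpha\beta}$ or $\Phi_{\alpha\beta}$ with $|\alpha|,|\beta|\leq\ell$. By \eqref{universal}, for every $M$ we have
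$$E(H_\eta^{-1}(M))=\bE_M[\eta]$$
with an analytic germ $\bE_M$.

For $N$ in normal coordinates, let $P_N$ be the linearization of $\bE_N$ at $\eta=0$. By \eqref{G}, a variation $h=(\delta q,f_\alpha)$ of the data generates the vector field $f\,\partial_z+g\,\partial_w$ with
\begin{equation}\label{field}
f=\sum f_\alpha(w)z^\alpha,\qquad g=\delta q(w)+2i\,\Phi_{\bar z}(z,0,w)\cdot\bar f_0(w).
\end{equation}
Call $N$ \emph{admissible} if $\det L_N\not\equiv0$ and $P_N$ is nondegenerate. For any germ $M$ put
$$\nu(M):=\max\{\nu(P_N):\ N\text{ is admissible and biholomorphic to }M\},$$
and $\nu(M):=-1$ if there is no such $N$. The maximum exists by Lemma \ref{rows}, and it is a biholomorphic invariant by definition.

\begin{propos}\label{main}
Let $M_0$ be admissible for a scheme, with $\nu(P_{M_0})=\nu(M_0)$. Let $\cI$ be sufficient for $P_0=P_{M_0}$, and let $m_j$ be the integers in \eqref{division} for $L_0=L_{M_0}$. Then there are an integer $K$, a Taylor polynomial $T$ of $E(M_0)$ of order at least $\max m_j$, and exceptional spaces $\cP_r$ supported in $\cI$, such that \eqref{nf2} is a complete convergent normal form of order $K$ for the class
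$$\cC=\{M:\ \Phi=\Phi_0+O(K+1),\ \ \nu(M)\leq\nu(M_0)\},$$
where $\Phi_0$ is the defining function of $M_0$.
\end{propos}

\begin{proof}
Take $k\geq\ell+m+3$ and $K_1\geq k$ as in Proposition \ref{nonlinear} for $\bE_0=\bE_{M_0}$, and put $K=K_1+s$. Let $M\in\cC$. By \eqref{universal}, $\bE_M=\bE_0+O(K_1)$.

We first check the hypothesis on $\nu(P_\eta)$. Let $\eta\in u^k\cO^D$ and $N=H_\eta^{-1}(M)$. Since $M_0$ is in normal coordinates, \eqref{G} gives $H_\eta=\id+O(k)$. So the defining function of $N$ is $\Phi_0+O(k)$, and
\begin{equation}\label{Lclose}
L_N=L_0+O(m+1).
\end{equation}
Compose $H_\eta$ with the map of type \eqref{G} for $N$ that has data $\epsilon h$. The composition has data $\eta+\epsilon Jh+O(\epsilon^2)$, where $Jh$ is read off from the product of $dH_\eta$ with the field \eqref{field}. No derivative of $h$ occurs, so $J$ is a matrix of functions. As $H_\eta=\id+O(k)$, we have $J=I+O(1)$. Thus $P_N=P_\eta J$ with $J$ invertible. If $P_\eta$ is nondegenerate, then $N$ is admissible and
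$$\nu(P_\eta)=\nu(P_N)\leq\nu(M)\leq\nu(P_0).$$

Let now $\eta$ be the solution given by Proposition \ref{nonlinear}. By \eqref{Lclose} we may apply Lemma \ref{tail} to $H_\eta^{-1}(M)$, which yields a map $H'$. Put $H_r=H_\eta\circ H'$. The second factor does not change $E$, so $H_r^{-1}(M)$ satisfies \eqref{nf2}. From $|\eta|\leq|u|^{k+1}$, \eqref{G} and $K\geq k+\ell$ we obtain
\begin{equation}\label{margin}
|\partial_z^\alpha(H_r-\id)(0,w)|\leq C_M|w|^{k+1},\qquad|\alpha|\leq\ell,\quad|w|<r,
\end{equation}
with $C_M$ independent of $r$. So $H_r$ is $r$-small when $r$ is small.

Conversely, the data of any $r$-small normalizing map are bounded by $|u|^k$ on $|u|<r$. They equal $\eta$ by Proposition \ref{nonlinear}. The factor $H'$ in \eqref{factor} is then determined by Lemma \ref{tail}. This proves part (1) of Definition \ref{complete}.

If $\varphi=\id+O(K+1)$, then $\varphi(M)\in\cC$, and $\varphi\circ H_r$ maps $N_r(M)$ onto $\varphi(M)$. It satisfies \eqref{margin} with a constant depending on $M$ and $\varphi$. So for small $r$ it is $r$-small, and by part (1) it is the normalizing map of $\varphi(M)$. This proves part (2).
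\end{proof}

\section{The generically Levi-nondegenerate case}

In this section we prove Theorem \ref{T1} by checking the hypotheses of Proposition \ref{main} for the Chern--Moser conditions.

\medskip
\noindent{\bf Choice of coordinates.}
The Levi degeneracy set of $M_0$ is a proper real-analytic subset. So it does not contain all the curves $z=cu$, $c\in\C^n$, in $M_0$. Take normal coordinates along a curve which it does not contain. Then $\Phi_{11}$ is a Hermitian form in $z$ whose determinant is not identically zero in $u$.

By polarization, the least order in $u$ of its coefficients is attained by its value on some constant vector. Splitting off this vector and repeating, we diagonalize the form over $\C\{u\}$. After extracting square roots of positive units, a change $(z,w)\mapsto(\mathsf C(w)z,w)$ gives
$$\Phi_{11}=\sum\varepsilon_ju^{m_j}|z_j|^2 .$$
Take $\beta_j=e_j$, so that $L_0=-2i\,\mathrm{diag}(\varepsilon_jw^{m_j})$. Lemma \ref{tail} with $\ell=1$ now brings $M_0$ to the form \eqref{nf1}.

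We use the scheme with $\ell=3$, $\beta_j=e_j$ and
$$E=\bigl(\Phi_{11},\ \Phi_{21},\ \Phi_{31},\ \tr\Phi_{22},\ \tr^2\Phi_{32},\ \tr^3\Phi_{33}\bigr).$$
This list has exactly $D$ real components.

\medskip
\noindent{\bf The order of the linearized system.}
For $N$ in normal coordinates, the variation of $\Phi$ under the field \eqref{field} is
\begin{equation}\label{dPhi}
\delta\Phi=\bigl(2\re(\Phi_z\cdot f)+\Phi_u\re g-\im g\bigr)\big|_{w=u+i\Phi}.
\end{equation}
Fix a small real $u_0\neq0$. We assign
\begin{itemize}
\item the weight $2j+|\alpha|+1$ to the term $(w-u_0)^jz^\alpha$ of $f$,
\item the weight $2j$ to the term $(u-u_0)^j$ of $\delta q$,
\item the weight $2j+a+b$ to the term $(u-u_0)^j$ in a component of $E$ coming from $\Phi_{ab}$.
\end{itemize}
Since $\Phi=O(|z|^2)$, formula \eqref{dPhi} shows that $P_N$ does not decrease weights.

For $N=M_0$, the weight-preserving part of $P_N$ is the operator of Chern and Moser \cite[Section 2]{CM} for the Levi form $\langle\cdot,\cdot\rangle$ at $u_0$. Let $\omega=\langle z,z\rangle$, and let $f_a$ be the part of $f$ of degree $a$ in $z$. From \eqref{dPhi}, this operator is given by
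\begin{align*}
\delta\Phi_{11}&=2\re\langle f_1,z\rangle-\omega\,\delta q', &\delta\Phi_{22}&=-2\omega\im\langle f_1',z\rangle,\\
\delta\Phi_{21}&=\langle f_2,z\rangle-2i\omega\langle z,f_0'\rangle, &\delta\Phi_{32}&=i\omega\langle f_2',z\rangle,\\
\delta\Phi_{31}&=\langle f_3,z\rangle, &\delta\Phi_{33}&=\tfrac16\omega^3\delta q'''-\omega^2\re\langle f_1'',z\rangle,
\end{align*}
followed by the traces. At $u_0$, the operator $\tr$ is a nonzero multiple of the trace of the Levi form.

The left column determines $\re\langle f_1,z\rangle$, $f_2$ and $f_3$. After substitution, the traces of the right column determine $\im\langle f_1',z\rangle$, $f_0''$ and $\delta q'''$. So this graded operator is surjective, and its kernel has dimension
$$\nu_0=n^2+4n+3 .$$
It follows that $P_{M_0}$ itself is surjective on formal series at $u_0$, with kernel of dimension $\nu_0$. A degenerate operator has an infinite-dimensional kernel at a generic point, by Lemma \ref{rows}. Hence $M_0$ is admissible and $\nu(P_{M_0})=\nu_0$.

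Let $\mathcal V_j$ and $\mathcal W_j$ be the source and the target modulo terms of weight $\geq j$. The computation above shows that $\dim\mathcal V_j-\dim\mathcal W_j=\nu_0$ for large $j$. Now let $N$ be any admissible hypersurface, and take $u_0\neq0$ small enough for $N$. By the remark after \eqref{equiv}, $P_N$ induces a surjection $\mathcal V_j\to\mathcal W_j$, and its kernel has dimension $\nu(P_N)$. For large $j$ this kernel embeds in $\mathcal V_j$, so $\nu(P_N)\leq\nu_0$.

We conclude that $\nu(M)\leq\nu_0=\nu(M_0)$ for every germ $M$. The class $\cC$ of Proposition \ref{main} therefore consists of all germs with the $K$-jet of $M_0$.

\medskip
\noindent{\bf Location of the exceptional terms.}
Take $\delta q=0$ and $f_0=0$ in \eqref{dPhi} for $M_0$, and let $\langle\cdot,\cdot\rangle_u$ denote the form $\Phi_{11}$. Then $\delta\Phi_{11}=2\re\langle f_1,z\rangle_u$. For $a=2,3$, the variation $\delta\Phi_{a1}$ equals $\langle f_a,z\rangle_u$ plus terms involving only $f_1,\dots,f_{a-1}$. Since the form is nondegenerate over $\K$, these three equations can be solved linearly for any right-hand side. So the set $\cI$ of the trace components is sufficient.

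The first three entries of $E(M_0)$ are polynomials of degree at most $\max m_j$, so they coincide with those of $T$. Together with $\Theta_{e_j}=-2i\Phi_{e_j}$, this shows that the normal forms produced by Proposition \ref{main} satisfy \eqref{nf1} and \eqref{nf1b}.

For uniqueness we need the converse for $r$-small maps. Let $H$ be $r$-small and let $N=H^{-1}(M)$ satisfy \eqref{nf1} and \eqref{nf1b}. The $3$-jet of $H$ along the axis agrees with that of the identity up to $O(k)$. By \eqref{universal}, the coefficients $p_{\alpha j}$ of $N$ with $|\alpha|\leq3$ agree with those of $M_0$ up to $O(k-s)$. We may take $k-s\geq\max m_j$, and then these polynomials are equal. So $N$ satisfies \eqref{nf2}. This completes the proof of Theorem \ref{T1}.

\section{The general case}

It remains to find a scheme for an arbitrary holomorphically nondegenerate germ. We use two known results.
\begin{itemize}
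\item A connected holomorphically nondegenerate real-analytic hypersurface is finitely nondegenerate outside a proper real-analytic subset \cite[Chapter XI]{BER}. In normal coordinates, finite nondegeneracy at $(0,u_0)$ means that the vectors $\partial_z\Theta_\beta(0,u_0)$ span $\C^n$.
\item At a finitely nondegenerate point of a real-analytic hypersurface, a formal automorphism tangent to the identity to sufficiently high order is the identity \cite{BER2}. Taking exponentials, we see that a formal infinitesimal automorphism vanishing there to sufficiently high order is zero.
\end{itemize}

\begin{propos}\label{scheme}
Every holomorphically nondegenerate germ is biholomorphic to a hypersurface which is admissible for some scheme. The list $E$ can be taken to consist of real and imaginary parts of coefficients $\Theta_{\alpha\beta}$.
\end{propos}

\begin{proof}
As in Section 4, choose normal coordinates along a curve which contains finitely nondegenerate points arbitrarily close to $0$. Call the resulting hypersurface $N$. There are $\beta_1,\dots,\beta_n$ with $\det L_N\not\equiv0$. Put $\ell_0=\max|\beta_j|$.

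Consider the fields \eqref{field}, now allowing all $f_\alpha$. The variation of $\Theta$ is
$$\delta\Theta=\Theta_z\cdot f(z,w)+\Theta_w\,g(z,w)+\Theta_{\bar z}\cdot\bar f(\bar z,\Theta)-\bar g(\bar z,\Theta),$$
and the field is an infinitesimal automorphism exactly when $\delta\Theta=0$. The coefficient $\delta\Theta_{\alpha\beta}$ is a linear differential expression in $\delta q$ and in the $f_\gamma,\bar f_\gamma$ with $|\gamma|\leq\max(|\alpha|,|\beta|)$. For $|\alpha|>\ell_0$ we have
$$(\delta\Theta_{\alpha\beta_j})_j=L_Nf_\alpha+\text{terms involving only $\delta q$ and $f_\gamma,\bar f_\gamma$ with }|\gamma|<|\alpha| .$$
Setting these coefficients equal to zero expresses every $f_\alpha$ as a differential operator applied to the real vector
$$h_0=(\delta q,\ \re f_\gamma,\ \im f_\gamma)_{|\gamma|\leq\ell_0}.$$
The coefficients of all these operators are holomorphic on one punctured disc. Substituting into the equations $\re\delta\Theta_{\alpha\beta}=\im\delta\Theta_{\alpha\beta}=0$, we get an infinite system over $\cD$ for $h_0$.

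We claim that this system has full column rank. Otherwise some nonzero column $v$ over $\cD$ is annihilated by all its rows. Choose a small real $u_0\neq0$ at which the coefficients of $v$ are holomorphic and $\det L_N\neq0$. For large $j$, the vector $h_0=v\bigl((u-u_0)^j\bigr)$ is nonzero. It defines a formal infinitesimal automorphism of $N$ at the finitely nondegenerate point $(0,u_0)$, whose order of vanishing tends to infinity with $j$. This contradicts the second result quoted above.

So finitely many rows already have full column rank. Choose $\ell\geq\ell_0$ so that they come from equations with $|\alpha|,|\beta|\leq\ell$. The system of all such equations, in the $D$ real unknowns given by $\delta q$ and $f_\gamma$ with $|\gamma|\leq\ell$, then has column rank $D$. Select $D$ independent rows, and let $E$ be the corresponding list of functions $\re\Theta_{\alpha\beta}$ and $\im\Theta_{\alpha\beta}$. Then $P_N$ is nondegenerate.
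\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Take a scheme from Proposition \ref{scheme}. Among the admissible hypersurfaces $N$ biholomorphic to $M_0$, choose one with maximal $\nu(P_N)$, and use it as the new $M_0$. Now apply Proposition \ref{main} with $\cI=\{1,\dots,D\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Let $\varphi:M\to M'$ be a biholomorphism and let $g$ be its $K$-jet. Then $g\in\mathcal G$ and $g(M)\in\cC$, and $\varphi\circ g^{-1}=\id+O(K+1)$ maps $g(M)$ onto $M'$. By part (2) of Definition \ref{complete}, for all small $r$ the two normal forms coincide and $H'_r=\varphi\circ g^{-1}\circ H_r$. Conversely, if they coincide for one $r$, then $H'_r\circ H_r^{-1}\circ g$ maps $M$ onto $M'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
Let $\eta_r$ be the data of $H_r$. The exceptional exponents tend to infinity, so \eqref{formal} gives $\ord(\eta_r-\eta_{r'})\to\infty$ as $r,r'\to0$. By \eqref{G} and the recursion in Lemma \ref{tail}, each Taylor coefficient of $N_r(M)$ depends on finitely many Taylor coefficients of $\eta_r$. This proves the first assertion.

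Let $\iota=0$. Then $\cN_r$ does not depend on $r$. Neither does $H_r$, by uniqueness, since an $r$-small map is $r'$-small for $r'<r$.

Let $\hat\varphi:M\to M'$ be a formal equivalence. Replacing $M$ by its image under the $K$-jet of $\hat\varphi$, we may assume that $\hat\varphi=\id+O(K+1)$. Then $\hat\varphi\circ H_r$ is a formal normalizing map for $M'$, and its data $\tilde\eta=O(k)$ satisfy $\bE_{M'}[\tilde\eta]=T$. By \eqref{formal} they are the data of $H'_r$. The formal uniqueness in Lemma \ref{tail} then gives $\hat\varphi\circ H_r=H_r'$. Hence $\hat\varphi$ converges.
\end{proof}

\end{document}
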